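\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\ZFP}{\mathsf{ZF}^-}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title{Forcing the Periodicity Pattern in a Solovay Model}
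\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
From an inaccessible cardinal in $L$ we construct a set-generic extension of $L$ in which all the classes $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$ have the prewellordering property, and every set of reals in $L(\mathbb R)$ is Lebesgue measurable and has the Baire, perfect set and Ramsey properties. So these regularity properties, together with the whole pattern of reduction and separation given by projective determinacy, have exactly the strength of one inaccessible cardinal. Granting the inaccessible, the third level of this result answers a question of Hoffelner.
\end{abstract}

\section{Introduction}

Projective determinacy ($\PD$) settles the classical questions on projective sets in two ways. It makes every projective set regular, and it distributes the following structural properties over the projective classes in a periodic pattern.

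\begin{definition}
Let $\Gamma$ be a pointclass.
\begin{itemize}
\item $\Gamma$ has the \emph{prewellordering property} if every $A\in\Gamma$ carries an ordinal valued map $y\mapsto|y|$ such that, with $|y|=\infty$ outside $A$, the two relations
\[ y\le^*y' \iff y\in A\wedge |y|\le|y'|,\qquad y<^*y'\iff y\in A\wedge|y|<|y'| \]
belong to $\Gamma$.
\item $\Gamma$ has the \emph{reduction property} if any two sets in $\Gamma$ have disjoint subsets in $\Gamma$ with the same union.
\item $\Gamma$ has the \emph{separation property} if any two disjoint sets in $\Gamma$ are contained in complementary sets from $\Gamma$.
\end{itemize}
\end{definition}

Prewellordering implies reduction, and reduction implies separation for the dual class. The prewellordering property holds for $\Pi^1_1$, passes from $\Pi^1_n$ to $\Sigma^1_{n+1}$, and passes from a lightface class to its relativizations and its boldface version \cite[4B]{Mos}. In $L$ it stays on the $\Sigma$-side from the second level on \cite{Add}. Under $\PD$ it holds for $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$, by the first periodicity theorem of Martin \cite{Mar} and Addison--Moschovakis \cite{AM}.

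Each half of this picture has been approached by forcing. Solovay \cite{Sol} obtained the regularity properties from an inaccessible cardinal. On the structural side, Hoffelner forced $\boldsymbol\Sigma^1_3$-separation over $L$ \cite{Ho1}, and then $\Pi^1_3$-reduction and $\Pi^1_3$-uniformization \cite{Ho2,Ho3}. Recently he obtained $\Sigma^1_n$-separation for all $n\ge3$ at once, and $\Pi^1_n$-uniformization for any single $n\geq 3$ \cite{Ho4}. See also \cite{KL} for sets of integers and for earlier announcements of Harrington. Hoffelner's extensions of $L$ preserve $\omega_1$, so by Shelah's theorem \cite{She} they contain non-measurable $\boldsymbol\Sigma^1_3$ sets. Over the canonical model with $n$ Woodin cardinals, $\boldsymbol\Sigma^1_{n+3}$-separation has been combined with regularity for $\boldsymbol\Sigma^1_{n+2}$ \cite{Ho5}, but there too regularity fails at the level where separation is forced. The last question of \cite{Ho1} asks for an extension of $L$ with both $\Sigma^1_3$-separation and the Baire property for $\Sigma^1_3$ sets. It is posed as a test for the general problem of how many consequences of determinacy can be forced together.

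There are reasons to suspect that such combinations are strong. If every real has a sharp, then $\boldsymbol\Sigma^1_3$-separation implies $\boldsymbol\Delta^1_2$-determinacy. This is the solution of the fourth Delfino problem by Steel and Woodin \cite{Ste,CL}. The twelfth Delfino problem asked whether projective measurability, Baire property and uniformization together imply $\PD$. They do not, by a theorem of Steel, but they imply that sharps exist and much more \cite{Woo,HS}. Whether they imply $\PD$ when uniformization is required to follow the periodic pattern is open \cite[\S14]{HM}. We show that for the \emph{first} periodicity theorem, regularity and periodicity together do not even give $0^\#$.

\begin{maintheorem}
If there is an inaccessible cardinal in $L$, then there is a set-generic extension $V^*$ of $L$ in which
\begin{enumerate}
\item for every $n\in\omega$, the classes $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$ have the prewellordering property, and
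\item every set of reals which is definable from reals and ordinals is Lebesgue measurable and has the Baire, perfect set and Ramsey properties.
\end{enumerate}
\end{maintheorem}

Thus in $V^*$ reduction holds for $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$, and separation holds for $\Sigma^1_{2n+1}$ and $\Pi^1_{2n+2}$, lightface and boldface. Measurability of all $\boldsymbol\Sigma^1_3$ sets makes $\omega_1$ inaccessible in $L$ \cite{She}, so the hypothesis is optimal.

\begin{corollary}
The theory $\ZFC+(1)+(2)$ is equiconsistent with $\ZFC$ plus the existence of an inaccessible cardinal.
\end{corollary}

The model $V^*$ is the L\'evy collapse of an inaccessible $\kappa$ over an extension $W$ of $L$. The proof has two parts. The first is a coding forcing which gives a prescribed structure $\N\in L$ of size $\kappa$ a $\Sigma^1_3$ presentation, keeps $\kappa$ inaccessible, and is symmetric enough that projective truth in $V^*$ can be computed from $\N$. The second is the choice of $\N$. Its elements carry hidden values, and a value can only be read in the presence of a ``clock'' showing a value at least as large. This makes $\Pi^1_{2n+3}$ truth a $\Sigma_1$ matter over certain admissible sets, where norms are available, and still leaves room to hide the next level.

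Several ingredients are borrowed. The forcing is a form of Jensen coding \cite{BJW,Fr} with David's localization \cite{Dav}. Friedman and Schrittesser \cite{FS} iterated such codings, using a Mahlo cardinal, while making all projective sets measurable. Unintended codes are excluded by killing stationary sets along a generic coding area, as in \cite{FF,FS,Ho1}. That a projective statement should be true as soon as a permitted extension makes it true is the guiding idea of \cite{Ho1,Ho4}. Raising the complexity of a predicate by witnesses goes back to Marker \cite{Mk}; compare also \cite{Ho4}. The last step is modelled on Solovay's theorem on invariant $\boldsymbol\Pi^1_1$-norms (see \cite[\S34]{Kec}). All properties of the coding forcing are proved here.

Section 2 sets up the decoding. Section 3 defines the coding forcing and proves its distributivity. In Section 4 we define $\N$, $W$ and $V^*$. Section 5 analyses projective truth in $V^*$ and proves the Main Theorem, and Section 6 contains a limitation and some questions.

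\section{Preliminaries}

\subsection{Notation}

The ground model is $L$, and $\kappa$ is its least inaccessible. The words cardinal, successor and singular, and the symbols $\beta^+$ and $|\gamma|$, refer to $L$. The letters $\alpha,\beta,\delta,\mu$ denote infinite cardinals below $\kappa$, unless another model is specified. Note that uncountable limit cardinals below $\kappa$ are singular. \emph{Small} means of size less than $\kappa$. A forcing is $\beta$-distributive if any $\beta$ dense open sets have dense intersection. The theory $\ZFP$ includes collection.

G\"odel pairing splits a set $y\subseteq\beta$ into \emph{columns} $(y)_n$, $n<\beta$. The set $y\oplus y'$ has $y$ on the even and $y'$ on the odd ordinals. Subsets of $\beta$ code sets of hereditary size at most $\beta$ in the usual way, which is absolute for transitive models of $\ZFP$.

An ordinal $\gamma$ is \emph{suitable} if $L_\gamma$ satisfies $\ZFP$ and has an inaccessible. Its least inaccessible is $\kappa^\gamma$. If $\gamma<\kappa$, then $|\gamma|\le\kappa^\gamma$, since otherwise $\kappa^\gamma$ would be inaccessible in $L$.

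We use the following standard facts.

\begin{fact}[\cite{Sol,Mat}]\label{solovay}
If $\kappa$ is inaccessible in $W$ and $g$ is $\Col(\omega,{<}\kappa)$-generic over $W$, then $W[g]$ satisfies item (2) of the Main Theorem.
\end{fact}

\begin{fact}[{\cite[Chapters 15 and 26]{Jech}}]\label{absorb}
Work in a universe where $\kappa=\omega_1$. Let $M\subseteq M'\subseteq M''$ be inner models of $\ZFC$, where $\kappa$ is inaccessible in $M$ and $M''$ is an extension of $M$ by a small forcing. For each $\chi<\kappa$ there are $\chi'<\kappa$ and a $\Col(\omega,[\chi,\chi'))$-generic $g'$ over $M'$ with $M''\subseteq M'[g']$.
\end{fact}

\subsection{Combinatorics below $\kappa$}

\begin{lemma}\label{regressive}
For every $\delta$ there is an injective function $r$ on the singular cardinals $\alpha\le\delta$ with $3\le r(\alpha)<\alpha$.
\end{lemma}
\begin{proof}
Use induction on $\delta$, which we may take to be singular. Let $(\delta_i:i<\cf\delta)$ be a continuous increasing sequence of cardinals with limit $\delta$ and $\delta_0>\cf\delta$, and let $r_i$ work for $\delta_i$. Using G\"odel triples, put $r(\delta)=\langle3,0,0\rangle$ and $r(\delta_i)=\langle4,i,0\rangle$. For the other $\alpha$ put $r(\alpha)=\langle5,i,r_i(\alpha)\rangle$, where $i$ is least with $\alpha<\delta_i$.
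\end{proof}

Let $\alpha$ be singular. \emph{Eventually} (below $\alpha$) means for all sufficiently large successor cardinals $\beta<\alpha$. Let $T_\alpha$ be the $<_L$-least cofinal subset of $\alpha$ whose order type equals its minimum. Then
\begin{equation}\label{T}
T_{\alpha'}\cap\alpha\ne T_\alpha\quad\text{whenever }\alpha<\alpha'.
\end{equation}
For $\xi<\alpha^+$ let $\nu(\alpha,\xi)$ be the least limit ordinal $\nu>\alpha$ such that $L_\nu$ contains $T_\alpha$ and an injection of $\xi$ into $\alpha$. Consider the product of the $\beta^+$, for $\beta<\alpha$ a successor. Let $f^\alpha_\xi$ be its $<_L$-least element which eventually strictly dominates all $f^\alpha_{\xi'}$ with $\xi'<\xi$ and all elements of the product lying in $L_{\nu(\alpha,\xi)}$. It exists, as only $\alpha$ functions have to be dominated.

\begin{lemma}\label{hulls}
Let $\Theta>\kappa^{++}$ be regular, and let $X\prec L_\Theta$ have size $\alpha$ with $\alpha\subseteq X$. Let $L_{\bar\Theta}$ be its transitive collapse.
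\begin{enumerate}
\item Either $\alpha\in X$ or $X\cap\kappa=\alpha$.
\item Suppose $\alpha$ is singular. Put $\xi=X\cap\alpha^+$ in the first case and $\xi=0$ in the second. Then $f^\alpha_\xi$ eventually dominates every element of the product which lies in $L_{\bar\Theta+\omega}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\alpha\notin X$, the least ordinal of $X$ above $\alpha$ is regular and is not a successor cardinal, so it is $\kappa$. For (2), in the first case $L_{\bar\Theta}$ has no injection of $\xi$ into $\alpha$, and in the second it does not contain $T_\alpha$. So $\nu(\alpha,\xi)\ge\bar\Theta+\omega$.
\end{proof}

We also attach a \emph{mark} $m(\alpha)$ to each singular $\alpha$. Suppose that there is a largest limit ordinal $\gamma>\alpha$ such that $\alpha$ is regular in $L_\gamma$, and that $L_\gamma$ thinks that its largest cardinal is $\alpha^{+(2+\xi)}$, where $\xi<\alpha$. Then $m(\alpha)$ is the $\xi$-th element of $L$. Otherwise $m(\alpha)=\emptyset$. If $y\in L_\kappa$ is the $\xi$-th element of $L$, we put $\Theta_y=\kappa^{+(2+\xi+1)}$.

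\subsection{Strings, labels and decoding}

A \emph{$\beta$-string} is a function from an ordinal $\le\beta^+$ into the subsets of $\beta$. Its values are its \emph{entries}, and it is \emph{total} if its length is $\beta^+$. A \emph{label} of length $\delta\le\kappa$ is a triple $A=(C,r,S)$. Here $C$ is a set of cardinals below $\delta$, and $r,S$ are functions on the cardinals below $\delta$ with $r(\alpha)<\alpha$ and $S(\alpha)\in L_{\alpha^+}$. All restrictions $A\res\beta$ with $\beta<\kappa$ must be in $L$.

For $\xi<\beta^{++}$ and $\zeta<\beta^+$, let $\mathsf b_{\xi,\zeta}$ be the $(\beta^+\cdot\xi+\zeta)$-th function from $\beta^+$ to $2$ in the order $<_L$. A set $y\subseteq\beta$ \emph{hits} $(\xi,\zeta)$ if $(y)_0$ codes a set which has a proper initial segment of $\mathsf b_{\xi,\zeta}$ as an element. An empty column hits nothing.

The \emph{decoding} of a total $\beta_0$-string $Z(\beta_0)$ consists of total $\beta$-strings $Z(\beta)$ for $\beta_0\le\beta<\kappa$, and possibly a label. They are given by three rules.
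\begin{itemize}
\item[(D1)] $\zeta\in Z(\beta^+)(\xi)$ iff only boundedly many entries of $Z(\beta)$ hit $(\xi,\zeta)$.
\item[(D2)] For singular $\alpha$, $Z(\alpha)(\xi)$ is the unique $y\subseteq\alpha$ such that, for some $n$ with $3\le n<\alpha$, the $n$-th column of $Z(\beta)(f^\alpha_\xi(\beta))$ is eventually $(T_\alpha\oplus y)\cap\beta$. If there is no unique such $y$, the entry is empty.
\item[(D3)] The decoding \emph{yields} the label $A$ of length $\kappa$ if column $2$ of $Z(\beta)(0)$ codes $A\res\beta$ for all sufficiently large successors $\beta$.
\end{itemize}
The string at any one level determines the higher strings and the label.

For suitable $\gamma$, the \emph{$\gamma$-decoding} is defined in the same way below $\kappa^\gamma$, using the cardinals and the objects $\mathsf b_{\xi,\zeta},T_\alpha,f^\alpha_\xi$ of $L_\gamma$. The string which is decoded need not belong to $L_\gamma$.

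\begin{lemma}\label{local}
Let $\gamma\le\gamma'$ be suitable, let $\beta<\kappa^{\gamma'}$ be a cardinal of $L_{\gamma'}$, and let $s$ be a $\beta$-string of length $(\beta^+)^{L_{\gamma'}}\le\gamma$ with $\gamma'$-decoding $Z$.
\begin{enumerate}
\item If $\gamma>\kappa^{\gamma'}$, then $\kappa^\gamma=\kappa^{\gamma'}$ and the two decodings of $s$ coincide.
\item Otherwise let $\alpha\le\kappa^\gamma$ be the cardinality of $\gamma$ in $L_{\gamma'}$. The $\gamma$-decoding of $s$ agrees with $Z$ below $\alpha$. If $\alpha<\kappa^\gamma$, its string at $\alpha$ is $Z(\alpha)\res(\alpha^+)^{L_\gamma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\gamma$-decoding only uses $L_{\kappa^\gamma}$, which gives (1). In (2) the two models have the same cardinals up to $\alpha$. If $\alpha<\kappa^\gamma$, they also agree on $T_\alpha$ and the $f^\alpha_\xi$, or on the $\mathsf b_{\xi,\zeta}$, for all $\xi<(\alpha^+)^{L_\gamma}$, as these are defined by $<_L$-least choices.
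\end{proof}

A label of length $\kappa^\gamma$ in the sense of $L_\gamma$ is \emph{absurd} if its function $r$ is injective on a final segment of the $L_\gamma$-singular cardinals below $\kappa^\gamma$. A $\gamma$-decoding is \emph{absurd} if it yields an absurd label, or if column $1$ of one of its entries codes a wellorder of type at least $\gamma$.

\begin{lemma}\label{absurd}
Let $M$ be a transitive model of $\ZFP$ of suitable height $\gamma$ in which $\kappa^\gamma$ is regular. Then no string in $M$ has an absurd $\gamma$-decoding.
\end{lemma}
\begin{proof}
The decoding belongs to $M$. But $M$ has no wellorder of type at least $\gamma$, and no injective regressive function on a club in $\kappa^\gamma$.
\end{proof}

\section{The coding forcing}

\subsection{Definition of the forcing}

A \emph{skeleton} is a set $a$ of \emph{nodes}, where each node $v$ has a \emph{kind} in $L_\kappa$ and an injective sequence $\pi_v$ of nodes, of small length, listing its \emph{predecessors}. The predecessor relation must be transitive and wellfounded. A set of nodes is \emph{closed} if it contains the predecessors of its elements. An \emph{embedding} is an injection $\eps$ which preserves kinds and satisfies $\pi_{\eps(v)}=\eps\circ\pi_v$. Let $t_v$ be the skeleton on the ordinal $\operatorname{dom}\pi_v$ for which $\pi_v$ is an embedding. The \emph{tag} $k_v$ is the pair of $t_v$ and the kind of $v$. Skeletons, closed sets and embeddings are always in $L$.

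A \emph{base function} assigns to each node a successor cardinal $\mu(v)$ with $k_v\in L_{\mu(v)}$. We require that $\mu(u)\le\mu(v)$ for predecessors $u$ of $v$, and that for each successor $\beta$ fewer than $\beta$ nodes have base at most $\beta$. A cardinal stands for a constant base function.

The forcing $\PP(a,\mu)$ will add an \emph{object} $Z$, that is, for each node $v$ a label $A_v$ of length $\kappa$ and total $\beta$-strings $Z_v(\beta)$ for $\beta\ge\mu(v)$. The task of $v$ is to certify that the strings of its predecessors are generic and are the intended ones. The certificate must not reveal the bases. This is why all requirements below concern only final segments of the levels.

A \emph{precondition} $p$ assigns to each $v$ a coordinate
\[ p(v)=\bigl(\delta,\ A,\ (s_\beta,R_\beta:\mu(v)\le\beta\le\delta)\bigr), \]
where $\delta$ is a cardinal called the \emph{top}, such that the following hold.
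\begin{itemize}
\item[(C1)] $A=(C,r,S)$ is a label of length $\delta$, and $s_\beta$ is a $\beta$-string of length $\ell(\beta)<\beta^+$. For successor $\beta$, column $2$ of $s_\beta(0)$ codes $A\res\beta$.
\item[(C2)] $R_\beta$ is a set of at most $\beta$ pairs $(\xi,\zeta)$ with $\zeta\in s_{\beta^+}(\xi)$. These are the \emph{restraints}.
\end{itemize}
Missing strings count as empty. Outside a small \emph{support} the top is $\omega$, and such trivial coordinates are omitted. We put $q\le p$ if in each coordinate the label and the strings are end-extended, the sets $R_\beta$ grow, and no new entry at level $\beta$ hits a pair in the set $R_\beta$ of $p$. An object \emph{obeys} $p$ if its labels and strings extend those of $p$ in this way.

For a successor $\beta$, the \emph{truncation} $p^{\ge\beta}$ drops all strings and restraints at levels below $\beta$ and keeps the labels. The dropped data form the \emph{lower part} $p^{<\beta}$. We use the same notation for objects. We write $p\circ\pi_v$ for the pullback of $p$ to $t_v$.

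An object or precondition on a skeleton $t$ \emph{confirms} $S(\alpha)$, where $\alpha$ is singular, if for each $\iota\in t$ the set $S(\alpha)(\iota,\beta)$ is eventually an initial segment of its string at $(\iota,\beta)$. Undefined values count as empty, so $\emptyset$ is always confirmed. A label $A$ \emph{avoids the mark} at $\alpha$ for the tag $k$ if either $\alpha$ is not a limit point of $C$, or $m(\alpha)$ is not of the form $(k,A\res\beta)$.

The next two definitions are made together.

\begin{definition}
Let $\gamma$ be suitable, and read all notions in the sense of $L_\gamma$. Let $\mu<\kappa^\gamma$ be a successor, let $k\in L_\mu$ be a tag with skeleton $t$, and let $x=(x_\iota:\iota\in t)$ be a sequence of total $\mu$-strings. The tuple $(k,\mu,x,A)$ is \emph{$\gamma$-correct} if
\begin{enumerate}
\item the $\gamma$-decodings of the $x_\iota$ form an object $Z$, and the conditions of $\PP(t,\mu)^{L_\gamma}$ obeyed by $Z$ form a generic filter over $L_\gamma$;
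\item $A=(C,r,S)$ is a label of length $\kappa^\gamma$ with $C$ unbounded, and for all sufficiently large singular $\alpha<\kappa^\gamma$, $A$ avoids the mark at $\alpha$ for $k$ and $Z$ confirms $S(\alpha)$.
\end{enumerate}
Let $p$ be a precondition, $v$ a node, and $\gamma<\kappa$ suitable with $|\gamma|\ge\mu(v)$. A label $A$ is \emph{secure} for $(p,v,\gamma)$ if for each successor $\mu<|\gamma|$ with $k_v\in L_\mu$, the forcing $\PP(t_v,\mu)$ forces the following about the union $Z$ of its generic filter. If $Z$ obeys $(p\circ\pi_v)^{\ge\beta'}$ for some successor $\beta'$ with $\mu,\mu(v)\le\beta'\le|\gamma|$, then $(k_v,\mu,(Z_\iota(\mu))_{\iota\in t_v},A)$ is $\gamma$-correct.
\end{definition}

\begin{definition}
$\PP(a,\mu)$ consists of the preconditions $p$ such that each coordinate $p(v)$ satisfies the following.
\begin{itemize}
\item[(C3)] Let $\alpha\in(\mu(v),\delta]$ be singular. For each $\xi<\ell(\alpha)$, eventually $f^\alpha_\xi(\beta)<\ell(\beta)$, and rule (D2) applied to the $s_\beta$ gives $s_\alpha(\xi)$. Moreover $\ell(\beta)\le f^\alpha_{\ell(\alpha)}(\beta)$ eventually.
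\item[(C4)] Let $\alpha\in(\mu(v),\delta]$ be singular. Then $A$ avoids the mark at $\alpha$ for $k_v$. If $\alpha<\delta$, then $p\circ\pi_v$ confirms $S(\alpha)$.
\item[(C5)] Let $\gamma$ be suitable with $\beta=|\gamma|\in[\mu(v),\delta]$. If $\beta=\kappa^\gamma$, then $A\res\beta$ is absurd or secure for $(p,v,\gamma)$. If $\beta<\kappa^\gamma$ and $\eta=(\beta^+)^{L_\gamma}\le\ell(\beta)$, then the $\gamma$-decoding of $s_\beta\res\eta$ is absurd or yields a label secure for $(p,v,\gamma)$.
\end{itemize}
\end{definition}

Formally, we define the forcings belonging to all the ordinals $\kappa^\gamma\le\kappa$ by recursion on $\kappa^\gamma$, and for each of them we define the requirements on $p(v)$ by recursion on the rank of $v$. Correctness is absolute for transitive models of $\ZFP$, and so is the forcing relation for it. Hence the recursion is absolute, and $\PP(t,\mu)^{L_\gamma}$ depends only on $t$, $\mu$ and $\kappa^\gamma$.

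The definition is invariant under isomorphisms of skeletons. We shall also use the following constantly.
\begin{itemize}
\item[$(*)$] The requirements on $p(v)$ involve other coordinates only through $p\circ\pi_v$, and they persist when those coordinates are extended. For a successor $\beta$, the requirements at levels $\ge\beta$ depend only on $p^{\ge\beta}$, and they do not change if $\mu$ is replaced by $\max(\mu,\beta)$.
\end{itemize}
For the last statement, note that $\beta'$ in the definition of security may always be increased within its range.

Write $\PP=\PP(a,\mu)$ and $\PP^{\ge\beta}=\PP(a,\max(\mu,\beta))$. By $(*)$, truncation maps $\PP$ into $\PP^{\ge\beta}$. Also, for closed $b$ the conditions supported in $b$ form a complete subforcing $\PP\res b$, with restriction as the projection.

\subsection{Extending and truncating conditions}

\begin{lemma}\label{extension}
Let $p\in\PP$ and let $p(v)$ be as above. Suppose we are given
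\begin{itemize}
\item a cardinal $\delta'>\delta,\mu(v)$ and ordinals $\ell^*(\beta)<\beta^+$,
\item sets $Y_\beta\subseteq\ell(\beta^+)\times\beta^+$ of size at most $\beta$,
\item a set $S^*\in L_{\delta^+}$, confirmed by $p\circ\pi_v$ if $\delta$ is singular.
\end{itemize}
Then $p$ can be extended at the coordinate $v$ alone, so that the top is $\delta'$, $C'=C\cup\{\delta\}$, $S'(\delta)=S^*$ and $\ell'(\beta)>\ell^*(\beta)$ for $\mu(v)\le\beta\le\delta'$. Moreover each $(\xi,\zeta)\in Y_\beta$ belongs to $R'_\beta$ if $\zeta\in s_{\beta^+}(\xi)$, and is hit by $s'_\beta(\ell(\beta))$ otherwise. This can be done at any small set of nodes simultaneously.
\end{lemma}
\begin{proof}
Let $n(\alpha)$ be a function as in Lemma~\ref{regressive} for $\delta'$. Extend the label as prescribed, with $r'(\alpha)=n(\alpha)$ and $S'(\alpha)=\emptyset$ for singular $\alpha>\delta$. Enlarge $R_\beta$ as prescribed. Let $X^\beta$ be the Skolem hull of $\beta\cup\{p(v),\delta',\ell^*\}$ in $L_{\kappa^{+3}}$, and put $\ell'(\beta)=X^\beta\cap\beta^+$. By Lemma~\ref{hulls}(1) we have $\beta\in X^\beta$, so $\ell'(\beta)>\ell(\beta),\ell^*(\beta)$.

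All new columns of all new entries are empty, with the following exceptions. First we fill three columns of the entry at position $\ell(\beta)$.
\begin{itemize}
\item For each pair in $Y_\beta$ which has to be hit, choose a proper initial segment of its $\mathsf b_{\xi,\zeta}$ which is not an initial segment of $\mathsf b_{\xi',\zeta'}$ for any $(\xi',\zeta')\in R'_\beta$. Column $0$ codes the set of these segments.
\item Column $1$ codes a wellorder of a type $\nu$ such that $\ell'(\beta)$ has size $\beta$ in $L_\nu$.
\item If $\beta$ is a new successor level, column $2$ codes $A'\res\beta$.
\end{itemize}
This completes the strings at singular levels $\alpha$. Put $y_\alpha=s'_\alpha(\ell(\alpha))$. Next, for each successor $\beta\geq\mu(v)$ with $n(\alpha)<\beta<\alpha$ and $\ell(\beta)\le f^\alpha_{\ell(\alpha)}(\beta)<\ell'(\beta)$, we write $(T_\alpha\oplus y_\alpha)\cap\beta$ into column $n(\alpha)$ of $s'_\beta(f^\alpha_{\ell(\alpha)}(\beta))$. No column is used by two different $\alpha$.

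We check (C3). Let $\ell(\alpha)\le\xi<\ell'(\alpha)$. Eventually $\alpha,\xi\in X^\beta$, so eventually $\ell(\beta)\le f^\alpha_\xi(\beta)<\ell'(\beta)$. Suppose that a column $n\ge3$ of these entries eventually has the form $(T_\alpha\oplus y)\cap\beta$. Then $n=n(\alpha')$ for some $\alpha'\ge\alpha$, and $\alpha'=\alpha$ by \eqref{T}. It follows that $\xi=\ell(\alpha)$ and $y=y_\alpha$. So (D2) gives the right entries. The function $\ell'\res\alpha$ is computed from the satisfaction relation of the collapse of $X^\alpha$, so Lemma~\ref{hulls}(2) gives the last clause of (C3).

Condition (C4) holds because $C'$ has no new limit points. In a new instance of (C5) with $\beta=\kappa^\gamma$ we have $\beta>\delta$, and $A'\res\beta$ is absurd. In any other new instance $\ell(\beta)<\eta\le\ell'(\beta)$. Then $\gamma<\nu$, and the entry at $\ell(\beta)$ makes the decoding absurd. The last assertion of the lemma follows from $(*)$.
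\end{proof}

Density arguments now show that the union of a generic filter $G$ is an object $Z$, that the labels $A_v$ are pairwise distinct, and that the decoding of any $Z_v(\beta)$ gives the higher strings of $v$ and the label $A_v$. Moreover $G$ consists exactly of the conditions obeyed by $Z$. Indeed, if $Z$ obeys $p$, then any $q\in G$ has an extension in $G$ whose labels and strings are longer than those of $p$. Adding the restraints of $p$ to it gives a common extension of $p$ and $q$. We therefore call $Z$ itself generic.

Fix a successor $\beta$. A condition is \emph{tall} if every node with base below $\beta$ has top at least $\beta$. Tall conditions are dense. We call $G$ \emph{$X$-generic} if it meets $D\cap X$ for each dense open $D\in X$.

\begin{lemma}\label{truncation}
\begin{enumerate}
\item If $p$ is tall and $q\le p^{\ge\beta}$ in $\PP^{\ge\beta}$, then $q\cup p^{<\beta}$ is a condition below $p$. Hence, if $G$ is generic, the truncations of its elements generate a $\PP^{\ge\beta}$-generic filter $G^{\ge\beta}$. Moreover $L[G]$ is an extension of $L[G^{\ge\beta}]$ by a small forcing.
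\item For each dense open $D\subseteq\PP$ there are $\beta$ dense open subsets of $\PP^{\ge\beta}$ with the following property. If $q$ lies in all of them, there is a set of at most $\beta$ conditions $d\in D$ with $q\le d^{\ge\beta}$ which is predense below every $p$ with $p^{\ge\beta}\le q$.
\item Let $X\prec L_\Theta$ be in $L$, with $\Theta>\kappa^{++}$ regular and $\beta\cup\{\beta,a,\mu\}\subseteq X$. If $G$ is generic and $G^{\ge\beta}$ is $X$-generic, then $G$ is $X$-generic.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (1) follows from $(*)$. In the quotient by $G^{\ge\beta}$, tall conditions with the same lower part are equivalent, and there are at most $\beta^+$ lower parts. This proves (1). It also shows that tall conditions with the same strings below $\beta$ and with compatible truncations are compatible, since we may unite their restraints.

There are at most $\beta$ possible sequences $\vec s$ of strings below $\beta$. Call $q$ \emph{good} for $\vec s$ if $q\le d^{\ge\beta}$ for some tall $d\in D$ with lower strings $\vec s$. Let $D_{\vec s}$ be the dense open set of those $q$ which are good for $\vec s$ or have no good extension.

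For (2), let $q$ be in every $D_{\vec s}$, and choose a witness for each $\vec s$ for which $q$ is good. If $p^{\ge\beta}\le q$, extend $p$ to a tall $d\in D$, with lower strings $\vec s$ say. Then $d^{\ge\beta}\le q$ is good for $\vec s$. So $q$ is good for $\vec s$, and the chosen witness is compatible with $d$.

For (3), suppose $D\in X$ and $G$ misses $D\cap X$. Then some tall $d\in G\cap D$ is incompatible with all elements of $D\cap X$. Its sequence $\vec s$ of lower strings is in $X$. Any $q\in G^{\ge\beta}\cap D_{\vec s}\cap X$ is good for $\vec s$ and has a witness in $X$. This witness is compatible with $d$, a contradiction.
\end{proof}

\subsection{Distributivity}

Let $a\subseteq L_\kappa$. Fix $y\in L_\kappa$, put $\Theta=\Theta_y$, and fix a parameter $z\in L_\Theta$ from which $a$ and $\mu$ are definable. Let $\theta_i$ be the $i$-th ordinal with $z\in L_{\theta_i}\prec L_\Theta$. Let $X^\beta_i$ be the Skolem hull of $\beta\cup\{z,\theta_i\}$ in $L_\Theta$.

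Let $\lambda<\kappa$ be a limit ordinal which exceeds no base. A decreasing sequence $(p_i:i<\lambda)$ is \emph{canonical} if one formula defines $p_i$ in $L_\Theta$ from $z$ and $\theta_i$, for all $i$. Let $\delta_i$ be the supremum of the tops of $p_i$. Stage $i$ \emph{serves} $v$ if the following hold.
\begin{itemize}
\item[(S1)] $p_{i+1}(v)$ extends a coordinate obtained from $p_i(v)$ by Lemma~\ref{extension} with $\delta'>\sup(X_i^{\delta_i}\cap\kappa)$, $\ell^*(\beta)=\sup(X^\beta_i\cap\beta^+)$ and $Y_\beta=X^\beta_i\cap(\ell(\beta^+)\times\beta^+)$.
\item[(S2)] For each successor $\beta\in[\mu(v),\delta_i]$, the condition $(p_{i+1}\circ\pi_v)^{\ge\beta}$ lies in every dense open subset of $\PP(t_v,\beta)$ which belongs to $X_i^\beta$.
\end{itemize}
The hulls $X_i^\beta$ can be computed in $L_{\theta_{i+1}}$. So a construction which meets such demands by $<_L$-least choices, takes unions at limits, and has all its data in $z$, is canonical. We take $y=\emptyset$ unless something else is said.

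\begin{lemma}\label{limit}
Let $(p_i:i<\lambda)$ be canonical. Suppose that each node is either never changed, or served at all sufficiently large stages. Suppose that $y$ is not of the form $(k_v,A\res\beta)$, where $A$ is the label of some $p_i(v)$. Then the union $p$ of the $p_i$ is a condition. Here the served nodes get the top $\alpha=\sup_i\delta_i$ and the empty string at level $\alpha$. For $\beta<\alpha$ their strings have length $X^\beta\cap\beta^+$, where $X^\beta=\bigcup_{i<\lambda}X^\beta_i$.
\end{lemma}
\begin{proof}
By $(*)$ we need only consider a served node $v$. Let $\beta\in[\mu(v),\alpha]$. Since $\lambda\le\beta$, the $X^\beta_i$ increase with $i$. So $X^\beta\prec L_\Theta$, and $X^\beta$ contains $v$ and all $p_i$. By (S1), $\sup(X^\beta\cap\kappa)=\alpha$. Thus $X^\alpha\cap\kappa=\alpha$, while for $\beta<\alpha$ we have $\beta\in X^\beta$ and $\ell(\beta)=X^\beta\cap\beta^+$.

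Let $\sigma:L_{\bar\Theta}\to X^\beta$ be the inverse of the collapse, and let bars denote preimages. Then $\bar\Theta$ is suitable with least inaccessible $\bar\kappa$. The $\bar\theta_i$ are exactly the $\theta<\bar\Theta$ with $\bar z\in L_\theta\prec L_{\bar\Theta}$. Hence
\begin{equation}\label{definable}
(\bar p_i:i<\lambda)\in L_{\bar\Theta+\omega}.
\end{equation}

Conditions (C1) and (C2) are clear. The first clause of (C3) is inherited from the $p_i$. Its last clause, at a singular $\beta\le\alpha$, follows from Lemma~\ref{hulls}(2), because $\ell\res\beta\in L_{\bar\Theta+\omega}$ by \eqref{definable}. For $\beta=\alpha$ we have $\bar\kappa=\alpha$, and \eqref{definable} shows that $\alpha$ is singular in $L_{\bar\Theta+\omega}$. By the choice of $\Theta$ we get
\begin{equation}\label{mark}
m(\alpha)=y.
\end{equation}
This gives the only new instance of (C4).

For (C5), let $\bar A$ be the union of the labels of the $\bar p_i(\bar v)$, and let $\bar s_\rho$ be the union of their strings at level $\rho$. Here $\rho$ ranges over the cardinals of $L_{\bar\Theta}$ in $[\beta,\bar\kappa)$.

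\medskip\noindent\textbf{Claim 1.} \emph{If $\beta<\alpha$, then the $\bar\Theta$-decoding of $s_\beta$ consists of the $\bar s_\rho$ and yields $\bar A$.}

We have $\bar s_\beta=s_\beta$. Since $X_i^\beta\subseteq X_i^{\sigma(\rho)}$, (S1) makes every $\bar s_\rho$ total in the sense of $L_{\bar\Theta}$. For the same reason, each pair in $X^\beta\cap(\sigma(\rho)^{++}\times\sigma(\rho)^+)$ lies in $Y_{\sigma(\rho)}$ at all large stages. According to its bit, it is either restrained from some stage on, or hit at positions whose preimages are cofinal in the length of $\bar s_\rho$. This verifies (D1). Rules (D2) and (D3) hold by (C3) and (C1) for the $p_i$ and elementarity.

\medskip\noindent\textbf{Claim 2.} \emph{Let $\mu'<\beta$ be a successor with $k_v\in L_{\mu'}$. Let $H$ be $\PP(t_v,\mu')$-generic with object $Z$, and suppose that $Z$ obeys $(p\circ\pi_v)^{\ge\beta'}$ for a successor $\beta'$ with $\mu',\mu(v)\le\beta'\le\beta$. Then $\sigma$ extends to an elementary embedding $L_{\bar\Theta}[\bar H]\to L_\Theta[H]$, where $\bar H$ is generic over $L_{\bar\Theta}$. It fixes $x=(Z_\iota(\mu'))_{\iota\in t_v}$.}

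Let $\beta''\in[\beta',\beta]$ be a successor above $\mu'$. By (S2), $H^{\ge\beta''}$ is $X^{\beta''}$-generic. By Lemma~\ref{truncation}(3), so is $H$. As $X^\beta$ is the union of these $X^{\beta''}$, the filter $H$ is $X^\beta$-generic and $\sigma$ lifts. Finally $x$ is given by a subset of $L_\beta$ which belongs to $X^\beta[H]$, so the collapse does not move it.

\medskip
Now consider an instance $\gamma$ of (C5) at level $\beta$ which is not inherited from some $p_i$. Either $\beta=\alpha=\kappa^\gamma$, or $\beta<\alpha$ and $(\beta^+)^{L_\gamma}=\ell(\beta)$. By \eqref{definable} the ordinal $\alpha$, respectively $\ell(\beta)$, is singular in $L_{\bar\Theta+\omega}$. So $\gamma\le\bar\Theta$.

Suppose first that $\gamma>\bar\kappa$, which includes the case $\beta=\alpha$. By Claim 1 and Lemma~\ref{local}(1), the label in question is $\bar A$. We show that it is secure. Let $Z$ be as in Claim 2. By elementarity the $\bar\Theta$-decoding of $x$ is the object of $\bar H$. This filter is generic over $L_{\bar\Theta}$, hence over $L_\gamma$. The set $C$ of $\bar A$ is unbounded by (S1). At singular cardinals above $\beta'$ the label of each $p_i(v)$ avoids the mark, and $Z$ confirms its values of $S$. By elementarity the corresponding statements hold for $\bar A$ and the object of $\bar H$. So $(k_v,\mu',x,\bar A)$ is $\gamma$-correct.

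Otherwise $\beta<\alpha$ and $\ell(\beta)<\gamma<\bar\kappa$. Let $\rho>\beta$ be the cardinality of $\gamma$ in $L_{\bar\Theta}$. For large $i$, the instance $\sigma(\gamma)$ of (C5) applies to $p_i(v)$ at level $\sigma(\rho)$. By Claim 1 and Lemma~\ref{local}(2), the $\gamma$-decoding of $s_\beta$ yields $\bar A\res\rho$ if $\rho=\kappa^\gamma$, and has the string $\bar s_\rho\res(\rho^+)^{L_\gamma}$ at level $\rho$ otherwise. This is the preimage of the label or string which that instance examines. So if that instance gives absurdity, then the $\gamma$-decoding of $s_\beta$ is absurd. If it gives a secure label $A^*$, then the $\gamma$-decoding of $s_\beta$ yields $\sigma^{-1}(A^*)$. For any $Z$ as in Claim 2, security for $(p_i,v,\sigma(\gamma))$ shows that $(k_v,\mu',x,A^*)$ is $\sigma(\gamma)$-correct. By Claim 2, $(k_v,\mu',x,\sigma^{-1}(A^*))$ is $\gamma$-correct. So $\sigma^{-1}(A^*)$ is secure.
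\end{proof}

\begin{theorem}\label{distributive}
Let $a$ be small, or let $a=\kappa$ with every node larger than its predecessors. Below, $\beta$ ranges over successors.
\begin{enumerate}
\item Let $b\subseteq a$ be small and $\delta<\kappa$. For $v\in b$ and $\mu(v)\le\beta<\delta$, let $\D_{v,\beta}$ consist of at most $\beta$ dense open subsets of $\PP(t_v,\beta)$. Then densely many $p$ satisfy $(p\circ\pi_v)^{\ge\beta}\in\bigcap\D_{v,\beta}$ for all these $v,\beta$.
\item $\PP^{\ge\beta}$ is $\beta$-distributive.
\item For $\beta<\delta$ let $\D_\beta$ consist of at most $\beta$ dense open subsets of $\PP^{\ge\beta}$. Then densely many $p$ satisfy $p^{\ge\beta}\in\bigcap\D_\beta$ for all $\beta<\delta$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $a$ is an ordinal $\rho\le\kappa$ in which each node is larger than its predecessors. We use induction on $\rho$, for all base functions at once.

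(1) Suppose that the predecessors of all nodes in $b$ lie below some $\rho'<\rho$. Pull the given sets back to dense open subsets of $(\PP\res\rho')^{\ge\beta}$. For each $\beta$ there are at most $\beta$ of them, so (3) for $\rho'$ applies, and only coordinates below $\rho'$ are changed. This settles the cases where $\rho$ is a successor ordinal or $\kappa$.

Otherwise let $\lambda=\cf\rho$, and let $(\rho_i:i<\lambda)$ be increasing and cofinal in $\rho$. The nodes with base at most $\lambda$ are bounded in $\rho$, so the demands with $\beta\le\lambda$ can be met by the first case. By Lemma~\ref{truncation}(1) it suffices to meet the others in $\PP^{\ge\lambda^+}$. There we build a canonical sequence of length $\lambda$. Stage $i$ changes only coordinates below $\rho_i$, serves all of them, and meets their given demands. This is possible by Lemma~\ref{extension} and the first case. Lemma~\ref{limit} applies at all limit stages and at the end.

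(2) Build a canonical sequence of length $\beta$ in $\PP^{\ge\beta}$. Stage $i$ serves the support of $p_i$, using (1), and enters the $i$-th given dense set. Apply Lemma~\ref{limit}.

(3) We use induction on $\delta$, for all base functions at once. If there is a largest successor $\beta<\delta$, deal with $\D_\beta$ by (2) and Lemma~\ref{truncation}(1), and with the rest by induction. Otherwise we may assume that $\delta$ is singular. Put $\beta_0=(\cf\delta)^+$. In $\PP^{\ge\beta_0}$, the demands for $\beta\in[\beta_0,\delta')$ define a dense open set for each $\delta'<\delta$, by induction. By (2) we can meet these sets for cofinally many $\delta'$. Return to $\PP$ by Lemma~\ref{truncation}(1), and treat the levels below $\beta_0$ by induction.
\end{proof}

\begin{corollary}\label{preservation}
Let $\PP$ be as in Theorem~\ref{distributive} and let $Z$ be generic. Then $\kappa$ is inaccessible in $L[Z]$. For each successor $\beta$, every subset of $\beta$ in $L[Z]$ lies in $L[Z^{<\beta}]$.
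\end{corollary}
\begin{proof}
Take a name for a function from $\beta$ to the ordinals. Apply Lemma~\ref{truncation}(2) to the $\beta$ dense sets deciding its values. By distributivity, one $q\in G^{\ge\beta}$ works for all of them. So the values are decided by elements of $G$ from a set in $L$ of at most $\beta$ conditions $d$ with $q\le d^{\ge\beta}$. Hence $\kappa$ stays regular. Such a $d$ is in $G$ iff $Z^{<\beta}$ obeys $d^{<\beta}$. So each subset of $\beta$ is computed from $Z^{<\beta}$ and one of at most $\beta^+$ constructible sets. Both assertions follow.
\end{proof}

\begin{lemma}\label{mixing}
Let $t$ be a closed subset of a small skeleton $t'$. Let $\mu'$ be a base function on $t'$ which is at most $\beta$ on $t$ and equal to the successor $\beta$ elsewhere. Let $Z$ be $\PP(t,\mu'\res t)$-generic and let $Y$ be $\PP(t',\beta)$-generic, with $Y\res t=Z^{\ge\beta}$. Then $Z\cup Y$ is $\PP(t',\mu')$-generic.
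\end{lemma}
\begin{proof}
If $q\in\PP(t',\beta)$, $p\in\PP(t,\mu'\res t)$ and $p^{\ge\beta}\le q\res t$, then by $(*)$ the union $p\cup q\res(t'\setminus t)$ is a condition whose truncation extends $q$. If $Y$ obeys $q$, then the filter of $Z$ contains such a $p$. It follows that the conditions obeyed by $Z\cup Y$ form a filter.

Let $D$ be dense open. By distributivity, $Y$ obeys some $q$ as in Lemma~\ref{truncation}(2). Let $D_0\subseteq D$ be the corresponding predense set. By the first sentence of this proof, $\{d\res t:d\in D_0\}$ is predense below every $p$ with $p^{\ge\beta}\le q\res t$. So $Z$ obeys $d\res t$ for some $d\in D_0$. Since $Y$ obeys $d^{\ge\beta}$, the object $Z\cup Y$ obeys $d$.
\end{proof}

\section{The ground model $W$ and its collapse}

\subsection{Diagrams}\label{diagrams}

We now choose the skeleton to be coded. Call a relation on $L_\kappa$ \emph{basic} if it is definable over $L_{\kappa^{++}}$ without parameters. Let $O$ be the theory of $L_{\kappa^{++}}$ with parameters from $L_\kappa$. For $j<\kappa\cdot\omega$ put
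\[ z_j=\bigl(L_\kappa,\ O,\ (\A_i:i<j)\bigr), \]
and let $\A_j$ be the least admissible level of $L$ which contains $z_j$.

From now on, the kind of a node says one of two things. Either the node is a \emph{clock} of some \emph{rank} $n\in\omega$, or it is a \emph{witness} of some rank $n\in\omega\cup\{-1\}$ with an \emph{index} $e\in L_\kappa$. (This rank has nothing to do with the predecessor relation.) A \emph{diagram} $X$ is such a skeleton together with a \emph{value} $d(v)\in\kappa\cup\{\infty\}$ for each node. Witnesses of rank $-1$ have value $\infty$. The coding forcing does not see the values. With the exception of $\N$ below, diagrams are elements of $L_\kappa$. We write $X\circ\eps$ for the pullback of $X$ along an embedding, and $X'\supseteq X$ if the inclusion is an embedding which preserves values.

Fix $n\in\omega$. The \emph{horizon} $h(X)$ is the supremum of the values other than $\infty$ of the clocks of rank $n$ in $X$. For $j<\kappa$, the diagram $X|j$ is obtained by changing to $\infty$ all values of rank greater than $n$, and all values of rank $n$ which exceed $j$. We call $j$ \emph{active} for $X$ if $h(X|j)=j$. The horizon is the largest active ordinal.

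\begin{definition}
A relation $P(e,X)$ between elements of $L_\kappa$ and diagrams is in $\Gamma^n$ if
\begin{itemize}
\item[($\Gamma$1)] there is a $\Sigma_1$ formula $\psi$ such that $P(e,X)$ holds iff $\A_{\kappa\cdot n+h}\models\psi(z_{\kappa\cdot n+h},e,X|h)$, where $h=h(X)$; and
\item[($\Gamma$2)] if $j$ is active for $X$ and $P(e,X|j)$ holds, then $P(e,X)$ holds.
\end{itemize}
It is in $\Delta^n$ if it depends only on $e$, the skeleton and the values of rank less than $n$, and is $\Delta_1$ over $\A_{\kappa\cdot n}$ in the parameter $z_{\kappa\cdot n}$.
\end{definition}

Let $U^n((\psi,e),X)$ say that $\psi$ is a $\Sigma_1$ formula and $\A_{\kappa\cdot n+j}\models\psi(z_{\kappa\cdot n+j},e,X|j)$ for some active $j$. Then $U^n\in\Gamma^n$, and every relation in $\Gamma^n$ is obtained from $U^n$ by fixing $\psi$.

\begin{lemma}\label{closure}
\begin{enumerate}
\item $\Delta^n\subseteq\Gamma^n\subseteq\Delta^{n+1}$. The class $\Delta^n$ contains the basic relations of $e$ and the skeleton. It is closed under Boolean operations, and under quantifiers over $L_\kappa$ and over $X'\supseteq X$.
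\item $\Gamma^n$ is closed under $\wedge$, $\vee$ and both quantifiers over $L_\kappa$.
\item If $P\in\Gamma^n$, then $P(e,X\circ\eps)$ is in $\Gamma^n$ as a relation of $(e,\eps)$ and $X$.
\item If $P\in\Gamma^n$, then so is $\forall X'\supseteq X\ P(e,X')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items (1) and (2) follow from admissibility and the choice of the $z_j$.

For (3), let $Y=X\circ\eps$ and let $j$ be active for $X$. Then $(X|j)\circ\eps=Y|j$, and $j'=h(Y|j)\le j$ is active for $Y$. By ($\Gamma$1), $P(e,Y|j)$ is equivalent to $P(e,Y|j')$, which implies $P(e,Y)$. This gives ($\Gamma$2). For $j=h(X)$ we have $j'=h(Y)$, and $\Sigma_1$ truth in $\A_{\kappa\cdot n+j'}$ is uniformly $\Sigma_1$ over $\A_{\kappa\cdot n+j}$. This gives ($\Gamma$1).

For (4), let $j$ be active for $X$. Let $Q_j$ say that $P(e,Y)$ holds for all $Y\supseteq X|j$ with $Y=Y|j$. All these $Y$ have horizon $j$, so by admissibility $Q_j$ is a $\Sigma_1$ statement about $X|j$ over $\A_{\kappa\cdot n+j}$. If $Q_j$ holds and $X'\supseteq X$, then $j$ is active for $X'$ and $P(e,X'|j)$ holds, so $P(e,X')$ holds. Conversely, suppose $P(e,X')$ for all $X'\supseteq X$, and let $h=h(X)$. Given $Y$ as in $Q_h$, restore the original values on $X$. The result $X'$ has horizon $h$ and $X'|h=Y$, so $P(e,Y)$ holds. Thus our relation is equivalent to $Q_h$ and follows from each $Q_j$.
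\end{proof}

A witness $v$ of rank $m-1$ with index $e$ is \emph{justified} in $X$ if $d(v)\ne\infty$ or $U^m(e,X\circ\pi_v)$ fails. A diagram is \emph{valid} if all its witnesses are justified, and \emph{$n$-valid} if those of rank less than $n$ are. By Lemma~\ref{closure}, failure of $n$-validity is in $\Gamma^n$. The next lemma says that $\Gamma^n$ cannot detect the justifications of the higher ranks.

\begin{lemma}\label{decoy}
Let $X$ be valid, possibly empty, and let $X'\supseteq X$ be $n$-valid. Then there is a valid $X''\supseteq X$ which has the same skeleton and satisfies the same $\Gamma^n$ relations as $X'$.
\end{lemma}
\begin{proof}
Let $h=h(X')$. Give the value $h+1$ to all witnesses outside $X$ which have rank at least $n$ and value $\infty$. This changes neither $h$ nor $X'|h$. So all $\Gamma^n$ relations keep their truth values, and in particular the result is $n$-valid. The remaining witnesses either lie in $X$ or have a value other than $\infty$.
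\end{proof}

\subsection{Definition of the universe}

In $L$ we build a valid diagram $\N$ on $\kappa$, in which each node is larger than its predecessors, and a base function $\mu_\N$, with the following property.
\begin{itemize}
\item[$(\dagger)$] Let $X\subseteq X'$ be valid, and let $\eps$ embed $X$ into $\N$, preserving values. For unboundedly many successors $\beta$, $\eps$ extends to a value preserving embedding of $X'$ which sends all new nodes to nodes of base $\beta$.
\end{itemize}
To do so, list the triples $(X,X',\eps)\in L_\kappa$ so that each occurs unboundedly often. If at some stage the triple is as in $(\dagger)$ for the part built so far, attach a fresh copy of $X'\setminus X$ along $\eps$. Give the new nodes a common successor base $\beta$ which exceeds all earlier bases and the number of nodes now present, and such that their tags lie in $L_\beta$. Validity is preserved, because justification only depends on a node and its predecessors.

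By $(\dagger)$, $\N$ has clocks of every rank and value, and every small closed set is the range of some $\pi_v$.

Let $\PP=\PP(\N,\mu_\N)$, and let $G$ be $\PP$-generic over $L$ with object $Z^G$. Let $g$ be $\Col(\omega,{<}\kappa)$-generic over $L[G]$, and put
\[ W=L[G],\qquad V^*=W[g]. \]
By Corollary~\ref{preservation} and Fact~\ref{solovay}, $V^*$ satisfies item (2) of the Main Theorem. We have $\omega_1^{V^*}=\kappa$ and $\omega_2^{V^*}=\kappa^+$. The same corollary shows that each hereditarily countable set of $V^*$ lies in some $L[G\res a][g\res\chi]$, with $a$ small and closed and $\chi<\kappa$. From now on we work in $V^*$, and we identify hereditarily countable sets with reals coding them.

\subsection{Certificates}

\begin{definition}
Let $\mu$ be a successor, $k\in L_\mu$ a tag with skeleton $t$, $x=(x_\iota:\iota\in t)$ a sequence of total $\mu$-strings, and $w$ a total $\mu$-string. The tuple $c=(k,\mu,x,w)$ is a \emph{certificate} if the following holds. Whenever $M\ni c$ is a countable transitive model of $\ZFP$ of suitable height $\gamma$ in which $\kappa^\gamma$ is regular, the $\gamma$-decoding of $w$ yields a label $A$ such that $(k,\mu,x,A)$ is $\gamma$-correct.
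\end{definition}

The set of certificates is $\Pi^1_2$. Indeed, the first sentence of the definition amounts to saying that the length of $w$ is a cardinal of $L$, which is $\Pi^1_2$, together with absolute statements about $c$ and that level of $L$.

\begin{lemma}\label{certificates}
\begin{enumerate}
\item For every node $v$ and successor $\mu\ge\mu_\N(v)$, the tuple
\[ \bigl(k_v,\ \mu,\ (Z^G_{\pi_v(\iota)}(\mu))_{\iota\in t_v},\ Z^G_v(\mu)\bigr) \]
is a certificate.
\item Let $(k,\mu,x,w)$ be a certificate. There is a unique node $v$ such that the decoding of $w$ yields $A_v$, and $k=k_v$. The decoding $Z$ of $x$ is $\PP(t_v,\mu)$-generic over $L$, and $Z_\iota(\beta)=Z^G_{\pi_v(\iota)}(\beta)$ for all $\iota$ and all sufficiently large $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $M$ and $\gamma$ be as in the definition. Then $\beta=|\gamma|>\mu$. By Lemma~\ref{local}(2), the $\gamma$-decoding of $w$ yields $A_v\res\beta$ if $\beta=\kappa^\gamma$, and passes through $Z^G_v(\beta)\res(\beta^+)^{L_\gamma}$ otherwise. It is not absurd, by Lemma~\ref{absurd}. So by (C5) it yields a label which is secure for some $p\in G$. The object $(Z^G\circ\pi_v)^{\ge\mu}$ is $\PP(t_v,\mu)$-generic and obeys $(p\circ\pi_v)^{\ge\mu}$. Correctness follows.

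(2) Apply the definition to the collapse of a countable elementary submodel of $H(\omega_2)$ containing the certificate. It follows that the decoding of $w$ yields a label $A$ such that $(k,\mu,x,A)$ is $\kappa^+$-correct. In particular $Z$ is generic over $L$. Choose $a$ and $\chi$ such that the certificate lies in $L[G\res a][g\res\chi]$.

Suppose that $(k,A)\ne(k_v,A_v)$ for all $v\in a$. Then there is $\beta$ such that $y=(k,A\res\beta)$ differs from $(k_v,A_v\res\beta)$ for all $v\in a$. We claim that $\{\alpha:m(\alpha)=y\}$ is stationary in $L[G\res a]$. Take a condition in $G\res a$ whose tops all exceed $\beta$. Below any extension of it, and given a name for a club, build a canonical $\omega$-sequence in $\PP\res a$ using $\Theta_y$. Stage $i$ serves all of $a$ and decides an element of the club above $\delta_i$. By Lemma~\ref{limit} the union is a condition. It forces its top $\alpha$ into the club, and $m(\alpha)=y$ by \eqref{mark}. This proves the claim. Small forcing preserves stationarity, so unboundedly many limit points of the set $C$ of $A$ have the mark $y$. This contradicts correctness. So $(k,A)=(k_v,A_v)$ for some $v\in a$, and $v$ is unique as the labels are distinct.

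Now fix $\iota$ and put $u=\pi_v(\iota)$. If $Z_\iota$ and $Z^G_u$ agree at one level, they agree at all higher levels. So suppose that they differ at every level from some $\beta_0$ on. We may assume that $\beta_0>\chi,\mu_\N(v)$, and that $Z$ confirms the values $S(\alpha)$ of $A_v$ for all singular $\alpha>\beta_0$. Let $(p_0,p')\in\PP\res a\times\Col(\omega,{<}\chi)$ force all this. Build a canonical $\omega$-sequence below $p_0$, with $\beta_0$ and the relevant names in $z$, which serves all of $a$. By Theorem~\ref{distributive}(3) we can also arrange that $p_{i+1}^{\ge\beta}$ lies in all dense open subsets of $(\PP\res a)^{\ge\beta}$ from $X_i^\beta$, for all successors $\beta\le\delta_i$.

Let $p$ be the union, with top $\alpha>\beta_0$, and let $s_\beta$ be the strings of $p(u)$. Let $\beta\in(\beta_0,\alpha)$ be a successor. By Lemma~\ref{truncation}(3), $(p,p')$ forces the generic filter to be $X^\beta$-generic. So it forces the first difference between $Z_\iota(\beta)$ and $Z^G_u(\beta)$ to lie below $X^\beta\cap\beta^+$, which is the length of $s_\beta$. Hence it forces that $s_\beta$ is not an initial segment of $Z_\iota(\beta)$. But by Lemma~\ref{extension} we can extend $p(v)$ so that $S(\alpha)(\iota,\beta)=s_\beta$ for all these $\beta$. Then $Z$ is forced not to confirm $S(\alpha)$, a contradiction.
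\end{proof}

For $c$ and $v$ as in (2), put $X(c)=\N\circ\pi_v$ and $c[\iota]=\pi_v(\iota)$. For certificates, the relation $c[\iota]=c'[\iota']$ is $\Sigma^1_3$. It holds iff there is a cardinal of $L$ below which the decodings of $x_\iota$ and $x'_{\iota'}$ have a common string.

\section{Proof of the Main Theorem}

\subsection{Presentations}

A \emph{frame} is a triple $D=(t,\mu,\chi)$, where $t\in L_\kappa$ is a skeleton with base function $\mu$, and $\chi<\kappa$. Put $\QQ_D=\PP(t,\mu)\times\Col(\omega,{<}\chi)$. A \emph{$D$-name} is a set $\tau\subseteq\omega\times\QQ_D$ which belongs to $L_\kappa$. As $\kappa$ stays regular, every real of a $\QQ_D$-generic extension $L[H]$ is $\tau^H$ for some $D$-name $\tau$.

A \emph{presentation} is a triple $(D,\eps,H)$. Here $\eps$ embeds $t$ into the skeleton of $\N$, and $H\in V^*$ is $\QQ_D$-generic over $L$ with an object which agrees with $Z^G\circ\eps$ at all sufficiently large levels. The \emph{diagram} of the presentation is $\N\circ\eps$. We allow the empty presentation.

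A frame $D'=(t',\mu',\chi')$ is a \emph{$(t',\beta)$-extension} of $D$ if $t'\supseteq t$, $\chi'\ge\chi$, and $\mu'$ is $\mu$ on $t$ and $\beta$ elsewhere. Here $\beta$ must be a successor above $\chi$ and all values of $\mu$. Then $\QQ_D$ is a complete subforcing of $\QQ_{D'}$, and we write $p'\res D$ for the projection.

\begin{lemma}\label{presentations}
Let $(D,\eps,H)$ be a presentation with diagram $X$.
\begin{enumerate}
\item Let $y$ be hereditarily countable. There are $t'\supseteq t$ and $\eps'\supseteq\eps$ such that for all large successors $\beta$ there is a presentation $(D',\eps',H')$ in which $D'$ is a $(t',\beta)$-extension of $D$, $H\subseteq H'$ and $y\in L[H']$. The range of $\eps'$ can be any sufficiently large small closed set, and on the new nodes the object of $H'$ is $(Z^G\circ\eps')^{\ge\beta}$.
\item Let $X'\supseteq X$ be valid with skeleton $t'$, and let $E\in L$. Suppose that for all large successors $\beta$ there is $(D',p')\in E$ such that $D'$ is a $(t',\beta)$-extension of $D$, $p'\in\QQ_{D'}$ and $p'\res D\in H$. Then for one of these pairs there is a presentation $(D',\eps',H')$ with diagram $X'$ and $H\cup\{p'\}\subseteq H'$.
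\end{enumerate}
\end{lemma}
\begin{proof}
Write $H=(Z,g_0)$. As $Z$ is decoded from a hereditarily countable set, there are a small closed $a\supseteq\operatorname{ran}\eps$ and $\chi_1<\kappa$ such that $H$ lies in $M=L[G\res a][g\res\chi_1]$. In (1) we also arrange $y\in M$.

In both parts we shall find $\eps'\supseteq\eps$ and $\beta$ such that $Y=(Z^G\circ\eps')^{\ge\beta}$ is $\PP(t',\beta)$-generic and $Y\res t=Z^{\ge\beta}$. Then $Z'=Z\cup Y$ is $\PP(t',\mu')$-generic by Lemma~\ref{mixing}. By Corollary~\ref{preservation}, all subsets of $\beta$ in $L[Z']$ lie in $L[Z]$. So $g_0$ is generic over $L[Z']$.

(1) Let $\eps'$ map $t'$ onto $a$. Every large successor $\beta$ is then as required. By Lemma~\ref{truncation}(1), $M$ is a small extension of $L[Y]$, and $L[Y]\subseteq L[Z'][g_0]\subseteq M$. Fact~\ref{absorb} gives the remaining part of $H'$.

(2) Work over $M$ with the quotient of $\PP$ by $G\res a$, for which $G$ is generic. Let $p$ be a condition of this quotient. By $(\dagger)$, choose $\beta$ and an embedding $\eps'\supseteq\eps$ of $X'$ whose new nodes have base $\beta$. Take $\beta$ above the bases of all nodes in $a$ and in the support of $p$, so large that the hypothesis applies and $Z^{\ge\beta}=(Z^G\circ\eps)^{\ge\beta}$. Choose $(D',p')\in E$ for this $\beta$, and let $q$ be the first component of $p'$. As $Z$ obeys $q\res t$, we can extend $p\res a$ inside $G\res a$ so that $(p\circ\eps)^{\ge\beta}\le(q\res t)^{\ge\beta}$. By $(*)$ we may then copy $q\res(t'\setminus t)$ to the new nodes.

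By genericity there are such $\beta,\eps',D',p'$ for which $Z^G\circ\eps'$ obeys $q$ on the new nodes. Then $Z'$ obeys $q$. Since $\kappa$ is inaccessible in $L[Z'][g_0]$, there is in $V^*$ a $\Col(\omega,[\chi,\chi'))$-generic filter over this model containing the rest of $p'$.
\end{proof}

\subsection{Projective truth in $V^*$}

A relation $E(D,\vec\tau,p,X)$ in $L$ \emph{represents} a formula $\varphi$ if, for every presentation $(D,\eps,H)$ with diagram $X$ and all $D$-names $\vec\tau$,
\[ V^*\models\varphi(\vec\tau^H)\iff\exists p\in H\ E(D,\vec\tau,p,X). \]

\begin{lemma}\label{upper}
Every $\Pi^1_{2n+2}$ formula is represented by a relation in $\Delta^n$. Every $\Sigma^1_{2n+3}$ formula is represented by a relation whose complement is in $\Gamma^n$.
\end{lemma}
\begin{proof}
By Shoenfield absoluteness, a $\Pi^1_2$ formula is represented by the forcing relation of $\QQ_D$, which is basic. Suppose $E$ represents $\varphi$. Then $\neg\varphi$ is represented by the relation ``$E$ holds for no condition compatible with $p$''.

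We claim that $\exists y\,\varphi$ is represented by the following relation:
\begin{quote}
there is a valid $X'\supseteq X$, with skeleton $t'$ say, such that for all large successors $\beta$ the set $E_\beta$ is predense below $p$.
\end{quote}
Here $E_\beta$ consists of all $p'\res D$ such that $E(D',\vec\tau,\tau',p',X')$ holds for some $(t',\beta)$-extension $D'$ of $D$, $p'\in\QQ_{D'}$, and some $D'$-name $\tau'$. Indeed, if $\varphi(\vec\tau^H,y)$ holds, then Lemma~\ref{presentations}(1) gives $X'$ such that $H$ meets $E_\beta$ for all $\beta$ beyond some bound. Some $p\in H$ forces this. Conversely, if $p\in H$ is as displayed, then Lemma~\ref{presentations}(2) gives a presentation in which $\tau'^{H'}$ is a witness.

It remains to compute complexities. Suppose $E\in\Gamma^n$, which includes the case $E\in\Delta^n$. The part of the displayed statement after ``such that'' is in $\Gamma^n$, and it is in $\Delta^n$ if $E$ is. Diagrams of presentations are valid, so by Lemma~\ref{decoy} we may replace ``valid $X'$'' by ``$n$-valid $X'$''. Now apply Lemma~\ref{closure}. If $E\in\Delta^n$, the complement of the new relation is in $\Gamma^n$. This leads from $\Pi^1_{2n+2}$ to $\Sigma^1_{2n+3}$. By the rule for negation, $\Pi^1_{2n+3}$ formulas are represented in $\Gamma^n$. If $E\in\Gamma^n$, the new relation is in $\Delta^{n+1}$. This takes care of $\Sigma^1_{2n+4}$ and $\Pi^1_{2n+4}$.
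\end{proof}

\begin{lemma}\label{lower}
If $P\in\Gamma^n$, then the set of pairs $(e,c)$ such that $e\in L_\kappa$, $c$ is a certificate and $P(e,X(c))$ holds is $\Pi^1_{2n+3}$.
\end{lemma}
\begin{proof}
We use induction on $n$, and it suffices to treat $U^n$. By validity and $(\dagger)$, $U^n(e,X(c))$ fails iff $\N$ has a witness $u$ of rank $n-1$ with index $e$ and value $\infty$ such that $\pi_u$ is the sequence of the $c[\iota]$. By Lemma~\ref{certificates}, the nodes of $\N$ are exactly the $c'[\iota']$. The kind of $u=c'[\iota']$ and the positions of its predecessors can be read from the tag of $c'$. So all requirements on $u$ other than $d(u)=\infty$ are $\Sigma^1_3$. This settles the case $n=0$.

Let $n\ge1$. Let $Q(\iota_0,\iota_1,X)$ say that $\iota_0$ has rank $n-1$, that $\iota_1$ is a clock of rank $n-1$, and that $d(\iota_0)\le d(\iota_1)<\infty$. Then $Q\in\Gamma^{n-1}$. We have $d(u)\ne\infty$ iff there are a certificate $c''$ and $\iota_0,\iota_1$ with $c''[\iota_0]=c'[\iota']$ and $Q(\iota_0,\iota_1,X(c''))$. By induction this is $\Sigma^1_{2n+2}$. So $d(u)=\infty$ is $\Pi^1_{2n+2}$, and the failure of $U^n(e,X(c))$ is $\Sigma^1_{2n+3}$.
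\end{proof}

\subsection{The norms}

Fix $n$ and a $\Pi^1_{2n+3}$ set $A$ of reals. By Lemma~\ref{upper} there is $N\in\Gamma^n$ such that, for every presentation with diagram $X$,
\begin{equation}\label{N}
\tau^H\in A\iff\forall p\in H\ N(D,\tau,p,X).
\end{equation}
We want to measure $\tau^H$ by the stage at which the right side is verified. The difficulty is that this stage depends on the presentation.

Let $o_j$ be the height of $\A_{\kappa\cdot n+j}$, for $j<\kappa$. Given $P\in\Gamma^n$ with formula $\psi$, let $P^\xi(e,X)$ say that, for some active $j$, we have $z_{\kappa\cdot n+j}\in L_\xi$ and $L_\xi\models\psi(z_{\kappa\cdot n+j},e,X|j)$. The following are immediate.
\begin{itemize}
\item $P^\xi$ increases with $\xi$ and implies $P$.
\item $P(e,X)$ implies $P^\xi(e,X)$ for some $\xi<o_{h(X)}$.
\item For $\xi<o_j$, $P^\xi(e,X)$ is equivalent to $P^\xi(e,X|j)$, and is uniformly $\Delta_1$ over $\A_{\kappa\cdot n+j}$.
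\end{itemize}
Let $F^\xi(D,\tau,p,X)$ say that $N^\xi(D,\tau,q,X)$ holds for all $q$ compatible with $p$. By genericity, $N^\xi$ holds on all of $H$ iff $F^\xi$ holds for some element of $H$. Let $\|\tau,H\|$ be the least such $\xi$, or $\infty$ if there is none. By \eqref{N}, genericity and admissibility, $\|\tau,H\|<o_{h(X)}$ if $\tau^H\in A$, and $\|\tau,H\|=\infty$ otherwise.

\begin{lemma}\label{bound}
There is a function $B$ on $\sup_{j<\kappa}o_j$ with the following properties. Each $B\res o_j$ maps into $o_j$ and is uniformly $\Sigma_1$ over $\A_{\kappa\cdot n+j}$ in $z_{\kappa\cdot n+j}$. If $(D_0,\eps_0,H_0)$ and $(D_1,\eps_1,H_1)$ are presentations and $\tau_0^{H_0}=\tau_1^{H_1}\in A$, then $\|\tau_1,H_1\|\le B(\|\tau_0,H_0\|)$.
\end{lemma}
\begin{proof}
Consider a skeleton $t\in L_\kappa$ and, for $i<2$, a frame $D_i$, an embedding $\sigma_i$ of its skeleton into $t$, a $D_i$-name $\tau_i$ and a condition $p_i\in\QQ_{D_i}$. Call these data a \emph{link} if for all large successors $\beta$ some condition of some $\QQ_{(t,\beta,\chi)}$ forces the following:
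\begin{quote}
there are $\QQ_{D_i}$-generic filters $H_i\ni p_i$ over $L$, whose objects agree along $\sigma_i$ with the generic object at all large levels, such that $\tau_0^{H_0}=\tau_1^{H_1}$.
\end{quote}
Being a link is basic. We first show that for every link and every $n$-valid diagram $X$ on $t$,
\begin{equation}\label{link}
F^\xi(D_0,\tau_0,p_0,X\circ\sigma_0)\ \Longrightarrow\ N(D_1,\tau_1,p_1,X\circ\sigma_1).
\end{equation}
The left side implies that $N(D_0,\tau_0,q,X\circ\sigma_0)$ holds for all $q$ compatible with $p_0$. This consequence and the right side are $\Gamma^n$ statements about $X$. So to derive the latter from the former we may assume, by Lemma~\ref{decoy}, that $X$ is valid. Apply Lemma~\ref{presentations}(2) to the empty presentation. We get a presentation with diagram $X$ which contains one of the conditions from the definition of a link. The resulting $H_i$ belong to presentations with diagrams $X\circ\sigma_i$. By \eqref{N} for $H_0$, the common real is in $A$. By \eqref{N} for $H_1$, the right side of \eqref{link} holds.

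Given $\xi$, let $j$ be least with $\xi<o_j$. Let $I\in\Gamma^n$ be the failure of $n$-validity. Consider all links, together with all diagrams $X=X|j$ on $t$ of horizon $j$, for which the left side of \eqref{link} holds. They form an element of $\A_{\kappa\cdot n+j}$. For each of them, \eqref{link} gives some $\xi'<o_j$ such that
\[ I^{\xi'}(X)\quad\text{or}\quad N^{\xi'}(D_1,\tau_1,p_1,X\circ\sigma_1). \]
By admissibility one $\xi'<o_j$ works for all of them. Let $B(\xi)$ be the least one. Then $B$ has the required definability.

Now let the two presentations be given, let $\xi=\|\tau_0,H_0\|$, and let $j$ be as above. Fix $p_0\in H_0$ satisfying $F^\xi$, and let $p_1\in H_1$ be arbitrary. Apply Lemma~\ref{presentations}(1) to the empty presentation and a hereditarily countable set from which $H_0$ and $H_1$ are decoded. Let the range of the embedding include the ranges of $\eps_0,\eps_1$ and a clock of rank $n$ with value $j$. We obtain a link and a valid diagram $X$ for which $j$ is active, such that the $X\circ\sigma_i$ are the diagrams of the given presentations. By ($\Gamma$2), $I(X|j)$ fails. The left side of \eqref{link} holds for $X|j$. So $N^{B(\xi)}$ holds for $p_1$ and $(X|j)\circ\sigma_1$, hence for $p_1$ and $X\circ\sigma_1$.
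\end{proof}

Let $\xi^*$ be the least ordinal above $\xi$ which is closed under $B$. By admissibility, $\xi\mapsto\xi^*$ also maps each $o_j$ into itself and is uniformly $\Sigma_1$ there. For $y=\tau^H\in A$ put
\[ |y|=\|\tau,H\|^*. \]
Every real has a presentation by Lemma~\ref{presentations}(1), and by Lemma~\ref{bound} the value $|y|$ does not depend on it.

\begin{lemma}
The relations $\le^*$ and $<^*$ of this norm are $\Pi^1_{2n+3}$.
\end{lemma}
\begin{proof}
Let $K_\le(D,\tau,\tau',p,X)$ say that there is $\xi<o_{h(X)}$ such that
\begin{itemize}
\item $F^\xi(D,\tau,p,X)$ holds, and
\item $F^{\zeta}(D,\tau',q,X)$ fails for all $q\le p$ and all $\zeta$ with $\zeta^*\le\xi$.
\end{itemize}
Define $K_<$ in the same way, with $\zeta<\xi^*$ in place of $\zeta^*\le\xi$. By the listed properties of the approximations, both relations are in $\Gamma^n$.

Let $y=\tau^H$ and $y'=\tau'^H$ for a presentation with diagram $X$. By genericity, $H$ meets $K_\le$ iff $y\in A$ and there is no $\zeta\ge\|\tau',H\|$ with $\zeta^*\le\|\tau,H\|$. This says that $y\le^*y'$. Likewise $H$ meets $K_<$ iff $y\in A$ and $\|\tau',H\|\ge\|\tau,H\|^*$, which says that $y<^*y'$.

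Let $K$ be either relation. Let $K'$ say that, if $\tau,\tau'$ are $D$-names and $p\in\QQ_D$, then some condition compatible with $p$ satisfies $K$. Then $K'\in\Gamma^n$, and $H$ meets $K$ iff all elements of $H$ satisfy $K'$.

Let $c=(k,\mu,x,w)$ be a certificate with skeleton $t$, and let $g_0$ be $\Col(\omega,{<}\chi)$-generic over $L[x]$. By Lemma~\ref{certificates}(2), these determine a presentation with frame $D=(t,\mu,\chi)$, diagram $X(c)$ and a filter $H$. By Lemmas~\ref{presentations}(1) and~\ref{certificates}(1), any two reals are named in a presentation of this form. So the comparison of $y$ and $y'$ given by $K$ holds iff
\begin{quote}
for all such $c,\chi,g_0$ and all $\tau,\tau',p\in L_\kappa$: if $\tau^H=y$, $\tau'^H=y'$ and $p\in H$, then $K'(D,\tau,\tau',p,X(c))$.
\end{quote}
Being a certificate and being generic over $L[x]$ are $\Pi^1_2$. For a condition $p$, membership in $H$ means that its first component is obeyed by the decoding of $x$ and its second lies in $g_0$. We use this reading for all $p$, which is harmless by the definition of $K'$. The hypotheses can then be checked by decoding $x$ below any sufficiently large cardinal of $L$, so they are $\Sigma^1_3$. The conclusion is $\Pi^1_{2n+3}$ by Lemma~\ref{lower}. Hence the whole statement is $\Pi^1_{2n+3}$.
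\end{proof}

So every $\Pi^1_{2n+3}$ has the prewellordering property in $V^*$. The property holds for $\Pi^1_1$ and passes from $\Pi^1_{2n+1}$ to $\Sigma^1_{2n+2}$ in $\ZFC$ \cite[4B.2, 4B.3]{Mos}. This proves item (1) of the Main Theorem, and item (2) was obtained in Section 4.2. \qed

\section{Further remarks and open problems}

The model $L(\mathbb R)^{V^*}$ satisfies $\mathsf{ZF}+\mathsf{DC}$ and the conclusion of the first periodicity theorem, and all its sets of reals have the four regularity properties. By \cite{Woo}, projective uniformization cannot be added to the Main Theorem. In $V^*$ it fails at the first possible place.

\begin{proposition}
In $V^*$ the $\Pi^1_2$ relation $\{(x,y):y\notin L[x]\}$ has no projective uniformization.
\end{proposition}
\begin{proof}
All sections of the relation are nonempty. Let $f$ be a total function which is projective in a real $z$. Choose a presentation with $z\in L[H]$. By enlarging $\chi$ we may assume that $L[H]=L[x]$ for a real $x$. By Lemma~\ref{upper}, whether $m\in f(x)$ depends on whether $H$ meets the $m$-th term of a sequence in $L$. So $f(x)\in L[x]$.
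\end{proof}

The inaccessible is needed for measurability, but not for the Baire property \cite{She}. Our proof uses it throughout, so it leaves open the following form of the question in \cite{Ho1}.

\begin{question}
Is $\boldsymbol\Sigma^1_3$-separation together with the Baire property for all $\boldsymbol\Sigma^1_3$ sets consistent relative to $\ZFC$ alone?
\end{question}

For the second periodicity theorem, the question from \cite{HM} mentioned in the introduction remains open. We also do not know the answer to the following, where no regularity is assumed.

\begin{question}
Can $\Pi^1_3$ have the scale property in a set-generic extension of $L$?
\end{question}

\end{document}
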